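\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{conject}[thm]{Conjecture}
\newtheorem{remark}[thm]{Remark}

\theoremstyle{plain}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
{\renewcommand\theinnercustomthm{#1}\innercustomthm}
{\endinnercustomthm}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\conv}{Conv}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Vertices of totally unimodular polyhedra]{The maximum number of vertices of a totally unimodular polyhedron via Euler tours}
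\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a polyhedron in $\R^d$ with a totally unimodular constraint matrix has at most $\binom{2d}{d}$ vertices if $d\geq 24$, and fewer than $1.44\binom{2d}{d}$ vertices for any $d$. The value $\binom{2d}{d}$ is attained in every dimension. The proof bounds the volume of the symmetric edge polytope of a regular matroid, using Seymour's decomposition theorem and a count of Euler tours.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $A$ be a totally unimodular matrix with $d$ columns, that is, a matrix whose minors all belong to $\{0,\pm1\}$. For an arbitrary real vector $b$, we call
$$\{x\in\R^d\mid Ax\leq b\}$$
a \emph{totally unimodular polyhedron}. Transportation polytopes, network flow polyhedra and their duals are all of this form. By a theorem of Heller \cite{Heller} from 1957, such a polyhedron has at most $d(d+1)$ facets. Equality holds for suitable systems of difference constraints
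\begin{equation}\label{eq:difference}
x_i-x_j\leq b_{ij}\qquad (0\leq i,j\leq d,\ i\neq j),\qquad\text{where } x_0=0.
\end{equation}

In this paper we consider the corresponding extremal problem for vertices. Among the polytopes \eqref{eq:difference}, the largest number of vertices is $\binom{2d}{d}$; see \cite{DS,GP}. For general totally unimodular polyhedra, the published bounds that we know of are superexponential. McMullen's upper bound theorem \cite{McMullen}, together with Heller's result, gives $2^{O(d)}d^{d/2}$. Elbassioni, Lotker and Seidel \cite{ELS} proved the bound $d!$ for matrices with entries $0$ and $1$. Bludov et al.\ \cite{Bludov} recently found a bound for real matrices with bounded subdeterminants, which in our case is again of order $2^{O(d)}d^{d/2}$. We show that the systems \eqref{eq:difference} are extremal in all large dimensions.

\begin{customthm}{\ref{thm:vertices}}
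A totally unimodular polyhedron in $\R^d$ has fewer than $1.44\binom{2d}{d}$ vertices. If $d\geq 24$, then the maximum number of vertices is exactly $\binom{2d}{d}$.
\end{customthm}

The maximum is also $\binom{2d}{d}$ for $d\leq4$. For $5\leq d\leq 23$ we do not determine it exactly, but we reduce the question to one about cubic graphs with at most $44$ vertices.

As in \cite{ELS,Bludov}, we bound the number of vertices by a volume. The rows of $A$ represent a regular matroid $M$, and the convex hull of the rows and their negatives is the \emph{symmetric edge polytope} of $M$ \cite{DJK}. Let $N(M)$ be its normalized volume. The result above follows from

\begin{customthm}{\ref{thm:volume}}
Every regular matroid $M$ of rank $d$ satisfies
$$N(M)\leq\max\left\{\binom{2d}{d},\ \frac49\cdot 54^{d/3}\right\}.$$
For $d\geq24$ the maximum is $\binom{2d}{d}$, and equality holds if and only if the simplification of $M$ is the cycle matroid of $K_{d+1}$.
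\end{customthm}

Our proof goes through Seymour's decomposition theorem \cite{Seymour}, which Nill \cite{Nill} also used to obtain a variant of Heller's bound. Graphic matroids cause no difficulty, so the work is in the cographic case and in $3$-sums.

For the cographic matroid of a $4$-regular graph, $N(M)$ is twice the number of Euler tours, which is easy to bound. The general cographic case reduces to cubic graphs. We make a cubic graph $4$-regular by contracting a random perfect matching, and we follow the effect of this on each simplex of a unimodular dissection. This gives the term $\frac49\cdot54^{d/3}$, where $54^{1/3}<3.78$. In particular, for large $d$, network flow polyhedra have exponentially fewer vertices than their duals can have.

Section \ref{sec:prep} collects the necessary background. We treat cographic matroids in Section \ref{sec:cographic}. In Section \ref{sec:gluing} we reduce the estimate for $3$-sums to an inequality for mixed areas in the plane. The main theorems are proved in Section \ref{sec:bound}, and Section \ref{sec:small} is about small dimensions.

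\section{Preparations}
\label{sec:prep}

\subsection{Unimodular systems}

For matroid terminology we refer to \cite{Oxley}.

\begin{defn}
A \emph{unimodular system} of rank $d$ is a finite family $(a_e)_{e\in E}$ of vectors spanning a $d$-dimensional real vector space $V$, such that all bases of $V$ contained in the family generate the same lattice $\Lambda$.
\end{defn}

The rows of a totally unimodular matrix of full column rank form a unimodular system. Conversely, writing a unimodular system in one of its bases yields a totally unimodular matrix. The matroids of unimodular systems are exactly the regular matroids. The matroid determines the system up to a linear isomorphism and the signs of the vectors (see \cite{DJK,Oxley}), hence we use the same letter $M$ for both. The linear relation among the vectors of a circuit can be written with coefficients $\pm1$.

Let $T\subseteq E$, and let $L$ be the span of the corresponding vectors. These vectors form a unimodular system in $L$ with lattice $\Lambda\cap L$. The images of the other vectors in $V/L$ form a unimodular system with lattice $\Lambda/(\Lambda\cap L)$, which represents the contraction $M/T$. In each of these spaces we scale the Lebesgue measure so that the lattice has covolume $1$, and we denote it by $|\cdot|$. The \emph{normalized volume} in dimension $d$ is $\Vol=d!\,|\cdot|$.

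Our graphs may have loops and multiple edges.

\begin{ex}\label{ex:systems}
Let $G$ be a connected graph with an arbitrary reference orientation. The \emph{graphic} system of $G$ consists of the differences $\mathbf v-\mathbf u$ of standard basis vectors, taken over the edges $\overrightarrow{uv}$.

For the \emph{cographic} system $M^*(G)$, we let $V$ be the dual of the space of real circulations on $G$, and we let $a_e$ assign to a circulation its value on $e$. The lattice $\Lambda$ is dual to the lattice of integer circulations, and the rank is $|E(G)|-|V(G)|+1$. We have $a_e=0$ if and only if $e$ is a bridge. Contracting a non-loop edge $e$ of $G$ removes $a_e$ from the system and changes neither $V$ nor $\Lambda$. Deleting a non-bridge edge $e$ of $G$ results in $M^*(G)/e$.
\end{ex}

\subsection{Symmetric edge polytopes and vertex numbers}

\begin{defn}\cite{DJK}
The \emph{symmetric edge polytope} of a unimodular system $M$ is
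$$Q_M=\conv\{\pm a_e\mid e\in E\}\subset V.$$
We put $N(M)=\Vol(Q_M)$, with $N(M)=1$ in rank $0$.
\end{defn}

Loops and parallel elements of $M$ have no effect on $Q_M$. For the complete graph $K_{d+1}$, the polytope is the convex hull of the root system of type $A_d$. Each root is a vertex of it, and its normalized volume is $\binom{2d}{d}$ \cite{ABHPS}. Every simple graphic matroid of rank $d$ comes from a connected spanning subgraph of $K_{d+1}$, so we have the following.

\begin{prop}\label{prop:graphic}
A graphic matroid $M$ of rank $d$ has $N(M)\leq\binom{2d}{d}$. Equality holds if and only if the simplification of $M$ is the cycle matroid of $K_{d+1}$.
\end{prop}

A \emph{basic simplex} of $M$ is the convex hull of $0$ and of the vectors $\varepsilon_ea_e$, $e\in\sigma$, where $\sigma$ is a basis and $\varepsilon_e=\pm1$. It has normalized volume $1$. Triangulate the facets of $Q_M$ without new vertices, and cone over the origin. This dissects $Q_M$ into $N(M)$ basic simplices, and the cones spanned by these simplices have disjoint interiors.

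\begin{prop}\label{prop:vertices_vs_volume}
Consider the polyhedra in $V^*$ that are defined by inequalities of the form $x(a_e)\leq b_e^+$ and $x(-a_e)\leq b_e^-$, some of which may be omitted. The maximum number of vertices of such a polyhedron is $N(M)$.
\end{prop}

\begin{proof}
At each vertex, choose $d$ linearly independent tight inequalities. They give a basic simplex, which lies both in $Q_M$ and in the normal cone of the vertex. Normal cones of distinct vertices have disjoint interiors, so there are at most $N(M)$ vertices.

For the converse we may assume that $M$ is simple. Take all the inequalities, with generic right hand sides close to $1$. We obtain a simple polytope. The $d$ inequalities that are tight at one of its vertices still determine a feasible point when every right hand side is changed to $1$, because infeasibility is an open condition. Thus the corresponding $d$ vectors lie on a common facet of $Q_M$, and the normal cone meets $Q_M$ exactly in the basic simplex. As the normal cones cover $V$, there are $N(M)$ of them.
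\end{proof}

\subsection{Facets and projections}

The polar of $Q_M$ is
$$P_M=\{x\in V^*\mid -1\leq x(a_e)\leq 1\text{ for each }e\in E\}.$$
A vertex $x$ of $P_M$ takes the values $\pm1$ on some basis, hence $x(a_e)\in\{0,\pm1\}$ for every $e$. Similarly, each edge of $P_M$ has a direction vector $u$ with $u(a_e)\in\{0,\pm1\}$ for every $e$. Indeed, the direction annihilates $d-1$ independent vectors $a_{e_1},\dots,a_{e_{d-1}}$, so we can take $u=\det(a_{e_1},\dots,a_{e_{d-1}},\,\cdot\,)$.

For a vertex $x$ of $P_M$, let $F_x$ be the facet of $Q_M$ on which $x$ equals $1$, and let $N_x$ be the normalized volume of $\conv(F_x\cup\{0\})$. Then $N(M)=\sum_xN_x$. We will use Cauchy's projection formula in the following form.

\begin{lemma}\label{l:cauchy}
Let $w\in\Lambda$ be a primitive vector. The image of $Q_M$ in $V/\R w$ has normalized volume
$\frac12\sum_x|x(w)|\,N_x$,
where $x$ runs over the vertices of $P_M$. In particular, for $w=a_e\neq 0$ this sum equals $N(M/e)$.
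\end{lemma}

\begin{proof}
The images of the facets with $x(w)>0$ tile the image of $Q_M$, and so do the images of those with $x(w)<0$. If $v_1,\dots,v_d$ are the vertices of a simplex in $F_x$, then $w-x(w)v_1$ lies in the span of the vectors $v_i-v_1$. Hence the image of the simplex has normalized volume
$$|\det(w,v_2-v_1,\dots,v_d-v_1)|=|x(w)|\cdot|\det(v_1,\dots,v_d)|.$$
Summing over a triangulation of each facet gives the claim.
\end{proof}

\subsection{Seymour's decomposition}

A \emph{triangle} is a circuit with three elements. The matroid $R_{10}$ is represented over the two-element field by the ten vectors of length five that have exactly three nonzero entries. The next statement combines Seymour's theorem with Brylawski's description of sums by generalized parallel connections; see also \cite[Section 11.4 and Chapter 13]{Oxley}.

\begin{thm}\cite{Seymour,Brylawski}\label{thm:seymour}
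Let $M$ be a regular matroid that is not graphic, not cographic, and not isomorphic to $R_{10}$. Then there is a regular matroid $\widetilde M$ on a set $E_1\cup E_2$ such that, with $T=E_1\cap E_2$ and $M_i=\widetilde M|E_i$, we have
$$M=\widetilde M\setminus T\qquad\text{and}\qquad r(M)=r(\widetilde M)=r(M_1)+r(M_2)-r(T).$$
Moreover, $T$ is either empty, or a single non-loop element, or a triangle. In these three cases, each set $E_i\setminus T$ has at least $1$, $2$, and $4$ elements, respectively.
\end{thm}

If $M$ is simple, then the last condition implies $r(M_i)>r(T)$ for $i=1,2$, because a simple regular matroid of rank $0$, $1$, or $2$ has at most $0$, $1$, or $3$ elements, respectively. It follows that both $M_1$ and $M_2$ have smaller rank than $M$.

\section{Cographic matroids and Euler tours}
\label{sec:cographic}

For a connected graph $G$, let us abbreviate $N(M^*(G))$ as $N^*(G)$. The goal of this section is the following estimate.

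\begin{thm}\label{thm:cographic}
A cographic matroid $M$ of rank $d\geq2$ satisfies $N(M)\leq\frac49\cdot54^{d/3}$.
\end{thm}

Let us first record what this means for flows.

\begin{cor}
Let $G$ be a connected digraph with $d=|E(G)|-|V(G)|+1\geq2$. For any demands and any lower and upper capacities, the polyhedron of feasible flows has at most $\frac49\cdot54^{d/3}$ vertices.
\end{cor}

\begin{proof}
If the polyhedron is not empty, translate it into the space of circulations. Then apply Proposition \ref{prop:vertices_vs_volume} and Theorem \ref{thm:cographic}.
\end{proof}

\subsection{Four-regular graphs}

By an \emph{Euler tour} of a $4$-regular graph we mean a choice of a pairing of the four half-edges at each vertex, such that the edges join up into a single closed trail. So a tour has neither a starting point nor a direction.

\begin{prop}\label{prop:euler}
Let $H$ be a connected $4$-regular graph with $k\geq1$ vertices. Then $N^*(H)$ is twice the number of Euler tours of $H$, and $N^*(H)\leq4\cdot3^{k-1}$.
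\end{prop}

\begin{remark}
The identity can also be derived from earlier work. K\'alm\'an and T\'othm\'er\'esz \cite[Section 6.4]{KT} express the volume of the symmetric edge polytope of a planar bipartite graph as a sum of arborescence numbers, taken over the Eulerian orientations of the dual graph. T\'othm\'er\'esz \cite{Tothmeresz} obtains the relevant facet volumes without assuming planarity, and the BEST theorem converts the arborescence numbers into numbers of tours. We give a direct proof, by showing that the volume obeys the classical vertex splitting recursion for Euler tours.
\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:euler}]
If $k=1$, then $H$ consists of two loops. It has two Euler tours, and its polytope is a square of normalized volume $4$. Suppose now that $k\geq2$.

Let $x$ be a vertex of $P_{M^*(H)}$. It is a circulation with values in $\{0,\pm1\}$, and we claim that it has no zero value. As all degrees in $H$ are even, the edges where $x$ vanishes form a subgraph with even degrees. If this subgraph had an edge, then it would contain a cycle. Adding and subtracting a unit flow around the cycle would give two points of $P_{M^*(H)}$ with midpoint $x$, which is impossible.

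Fix a vertex $v$ of $H$, and let $h_1,\dots,h_4\in V$ be the functionals that measure the outflow along the four half-edges at $v$. Put $w_j=h_1+h_j$ for $j=2,3,4$. Two of the numbers $x(h_i)$ are $1$ and two are $-1$. Hence $|x(w_j)|=2$ for exactly one $j$, and $x(w_j)=0$ for the other two. Therefore
\begin{equation}\label{eq:split}
N^*(H)=\sum_xN_x=\sum_{j=2}^4\ \frac12\sum_x|x(w_j)|\,N_x.
\end{equation}

Let $H_j$ be obtained by splitting $v$ into two vertices of degree two, one of which receives the first and the $j$th half-edges. Let $H_j^+$ be $H_j$ with an extra edge $f$ between the two new vertices. Since $H_j^+/f=H$, the system $M^*(H_j^+)$ consists of $M^*(H)$ and the additional vector $a_f=\pm w_j$.

If $H_j$ is disconnected, then $f$ is a bridge, so $w_j=0$ and the $j$th term of \eqref{eq:split} vanishes. In this case no Euler tour uses the corresponding pairing at $v$.

If $H_j$ is connected, then $w_j$ is primitive, and the image of $M^*(H)$ in $V/\R w_j$ is $M^*(H_j)$. By Lemma \ref{l:cauchy}, the $j$th term equals $N^*(H_j)$. Suppressing the two vertices of degree two only removes parallel elements from $M^*(H_j)$. It leaves a connected $4$-regular graph on $k-1$ vertices, whose Euler tours correspond to those of $H$ that use the given pairing at $v$. Both claims now follow by induction.
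\end{proof}

\subsection{Cubic graphs}

\begin{lemma}\label{l:cubic}
For every cographic matroid $M$ of rank $d\geq2$, there is a connected bridgeless cubic graph $G$ with $2d-2$ vertices such that $N(M)\leq N^*(G)$.
\end{lemma}

\begin{proof}
Write $M=M^*(G)$ for a connected graph $G$. Contracting bridges and suppressing vertices of degree two does not change the polytope. Since $d\geq2$, we may therefore assume that $G$ is bridgeless and that all of its degrees are at least three.

Suppose that a vertex $v$ has degree at least four. The outflow functionals of any three half-edges at $v$ are nonzero, so their three pairwise sums cannot all vanish. Choose two half-edges with a nonzero sum, move them to a new vertex, and join this vertex to $v$ by a new edge. This adds one nonzero vector to the system and preserves $V$ and $\Lambda$. Hence the graph stays bridgeless, and $N^*$ does not decrease. Repeating the step, we arrive at a cubic graph. The rank is still $d$, so the number of vertices is $2d-2$.
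\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cographic}]
By Lemma \ref{l:cubic} we may assume that $M=M^*(G)$, where $G$ is a connected bridgeless cubic graph on $2d-2$ vertices. Such a graph has no loops. Dissect $Q_M$ into basic simplices, as in Section \ref{sec:prep}, and let $\sigma_1,\dots,\sigma_{N(M)}$ be their bases.

Let $J$ be a perfect matching of $G$. The contraction $H=G/J$ is a connected $4$-regular graph with $d-1$ vertices. The system $M^*(H)$ consists of the vectors $a_e$, $e\notin J$, and it has the same space and lattice as $M$. For $e\in J$, let $f$ and $g$ be the other two edges at one endpoint of $e$. Then $f,g\notin J$ and $a_e=\pm a_f\pm a_g$, whence
$$\pm\tfrac12a_e\in Q_{M^*(H)}.$$

In each simplex of the dissection, replace every vertex $\pm a_e$ with $e\in J$ by $\pm\frac12a_e$. The new simplices lie in $Q_{M^*(H)}$. They span the same cones as the old ones, so their interiors are disjoint. Together with Proposition \ref{prop:euler}, this gives
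\begin{equation}\label{eq:halving}
\sum_{i=1}^{N(M)}2^{-|\sigma_i\cap J|}\leq N^*(H)\leq4\cdot3^{d-2}.
\end{equation}

In a bridgeless cubic graph, every vertex set of odd size is left by at least three edges. Hence by Edmonds' theorem \cite{Edmonds}, the constant vector $\frac13$ belongs to the perfect matching polytope. In other words, we may choose $J$ at random so that each edge is in $J$ with probability $\frac13$. Then $|\sigma_i\cap J|$ has expectation $d/3$ for each $i$. Taking expectations in \eqref{eq:halving} and using Jensen's inequality, we obtain
$$N(M)\leq 2^{d/3}\cdot4\cdot3^{d-2}=\tfrac49\cdot54^{d/3}.\qedhere$$
\end{proof}

\section{Gluing along an element or a triangle}
\label{sec:gluing}

In this section we estimate the volume for the sums that occur in Theorem \ref{thm:seymour}.

\begin{thm}\label{thm:gluing}
Let $\widetilde M$, $M_1$, $M_2$ and $T$ be as in Theorem \ref{thm:seymour}. Put $N_i=N(M_i)$ and $n_i=N(M_i/T)$.
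\begin{itemize}
\item[(i)] If $T$ is empty, then $N(\widetilde M)=N_1N_2$.
\item[(ii)] If $T$ is a single element, then $N(\widetilde M)\leq\frac12N_1N_2$.
\item[(iii)] If $T$ is a triangle, then the numbers $W_i=\sum_{t\in T}N(M_i/t)-6n_i$ satisfy $0\leq W_i\leq N_i-6n_i$, and
$$N(\widetilde M)\leq N_1n_2+n_1N_2-6n_1n_2+\tfrac14W_1W_2.$$
\end{itemize}
\end{thm}

Part (i) is the usual formula for the volume of a free sum. For the other two parts we need two lemmas. The first describes the slices of a symmetric edge polytope parallel to $T$, and the second is a planar inequality.

\subsection{Slices}

Let $M$ be any unimodular system, and let $T$ be a single nonzero vector or a triangle in it. We identify the elements of $T$ with their vectors. In the second case we choose the signs so that $T=\{t_1,t_2,t_3\}$ with $t_1+t_2+t_3=0$. Let $L$ be the span of $T$, and let $K=\conv(\pm T)\subset L$, which is a segment or a hexagon.

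Denote by $\|\cdot\|$ the norm on $V$ with unit ball $Q_M$. For a coset $\xi\in V/L$, let $c(\xi)$ be the minimum of the norm on $\xi$, and let $S(\xi)\subset\xi$ be the polytope on which it is attained.

\begin{lemma}\label{l:slices}
For every coset $\xi$ and every $s\geq0$,
$$\{\eta\in\xi\mid\|\eta\|\leq c(\xi)+s\}=S(\xi)+sK.$$
\end{lemma}

\begin{proof}
The right side is contained in the left side because $K\subseteq Q_M$. For the other inclusion, we first show that if $\eta\in\xi$ and $\|\eta\|>c(\xi)$, then there is a vector $t\in\pm T$ such that
\begin{equation}\label{eq:descent}
\|\eta-\varepsilon t\|=\|\eta\|-\varepsilon\quad\text{for all small }\varepsilon>0.
\end{equation}

We have $\|\eta\|=\max_{x\in P_M}x(\eta)$. Let $F$ be the face of $P_M$ where this maximum is attained. For \eqref{eq:descent} it suffices to find $t\in\pm T$ with $x(t)=1$ for all $x\in F$. Let $\rho\colon V^*\to L^*$ be the restriction map. Then $0\notin\rho(F)$. Indeed, if some $x\in F$ vanished on $L$, then each $\eta'\in\xi$ would satisfy $\|\eta'\|\geq x(\eta')=x(\eta)=\|\eta\|$.

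If $T$ is a single vector, then $\rho(F)$ is a subinterval of $[-1,1]$ with integer endpoints that avoids $0$. So it is $\{1\}$ or $\{-1\}$, as required.

If $T$ is a triangle, let us describe points of $L^*$ by their values on $t_1,t_2,t_3$. Each vertex of $\rho(F)$ is then a permutation of $(1,-1,0)$. These six points are the vertices of a centrally symmetric hexagon. Since $\rho(F)$ avoids the origin, it can only use some of three consecutive vertices. If it used both the first and the third, then they would span an edge of $\rho(F)$, whose direction is a permutation of $(1,1,-2)$. But each edge of $\rho(F)$ is parallel to the image of an edge of $F$, so it has a direction vector with entries in $\{0,\pm1\}$. This contradiction shows that $\rho(F)$ lies on one side of the hexagon. On each side, one of the vectors $\pm t_i$ is identically $1$. This proves \eqref{eq:descent}.

Now take any $\eta\in\xi$, and let $\|\cdot\|_K$ be the norm on $L$ with unit ball $K$. The points $\eta'\in\xi$ with $\|\eta'\|+\|\eta-\eta'\|_K\leq\|\eta\|$ form a nonempty compact set. Choose a point $\eta'$ of minimal norm in it. By \eqref{eq:descent}, applied to $\eta'$, we must have $\|\eta'\|=c(\xi)$. Hence $\eta'\in S(\xi)$ and $\|\eta-\eta'\|_K\leq\|\eta\|-c(\xi)$, which gives the required inclusion.
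\end{proof}

Next we turn Lemma \ref{l:slices} into volume formulas. Recall that $N(M)=\int_Ve^{-\|\eta\|}\,d\eta$. The function $c$ is the norm on $V/L$ with unit ball $Q_{M/T}$, so the measure $d\mu=e^{-c(\xi)}\,d\xi$ has total mass $N(M/T)$. By Fubini's theorem and Lemma \ref{l:slices},
$$N(M)=\int_{V/L}\int_0^\infty e^{-s}\,|S(\xi)+sK|\,ds\,d\mu(\xi).$$
If $T$ is a single vector, then $|S+sK|=|S|+2s$, and thus
\begin{equation}\label{eq:element}
N(M)=\int\big(|S|+2\big)\,d\mu.
\end{equation}

Suppose that $T$ is a triangle. For a convex polygon $S$ parallel to $L$, possibly degenerate, let $w_t(S)$ be the length of its projection along $t$, and put $w(S)=\sum_{t\in T}w_t(S)$. The hexagon $K$ is the Minkowski sum of the three segments $[-t/2,t/2]$, and it has area $3$. Hence $|S+sK|=|S|+s\,w(S)+3s^2$, and
\begin{equation}\label{eq:triangle}
N(M)=\int\big(|S|+w(S)+6\big)\,d\mu.
\end{equation}
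For $t\in T$, the norm that belongs to $M/t$ is the quotient of $\|\cdot\|$. Its sublevel sets on the image of $\xi$ are the projections of the sets $S(\xi)+sK$, and these have length $w_t(S(\xi))+2s$. So $N(M/t)=\int(w_t(S)+2)\,d\mu$. Summing over $t$ gives
\begin{equation}\label{eq:widths}
\int w(S)\,d\mu=\sum_{t\in T}N(M/t)-6N(M/T).
\end{equation}

\subsection{Mixed areas}

\begin{lemma}\label{l:mixed}
Let $T$ be a triangle. Any two convex polygons $S,S'\subset L$, possibly degenerate, satisfy
$$|S+S'|\leq|S|+|S'|+\tfrac14w(S)\,w(S').$$
\end{lemma}

\begin{proof}
Put $r=w(S)/4$. We claim that $S$ is contained in a translate of $rK$. Let $u_1,u_2,u_3\in L^*$ take the values $(0,1,-1)$, $(-1,0,1)$ and $(1,-1,0)$, respectively, on $(t_1,t_2,t_3)$. Then $u_1+u_2+u_3=0$, and $K$ is defined by the inequalities $|u_i|\leq1$. Write $u_i(S)=[\alpha_i,\beta_i]$. The length of this interval is $w_i=w_{t_i}(S)$. We need to find numbers
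$$p_i\in[\beta_i-r,\ \alpha_i+r]\quad\text{with}\quad p_1+p_2+p_3=0,$$
since then $S\subseteq p+rK$ for the point $p\in L$ with $u_i(p)=p_i$.

Each $w_i$ is at most the sum of the other two, so $w_i\leq2r$ and the three intervals are nonempty. Furthermore $\beta_1\leq-\alpha_2-\alpha_3$, which gives $\beta_1+\beta_2+\beta_3\leq w_2+w_3$. Averaging this with the two analogous inequalities, we get $\sum\beta_i\leq\frac23w(S)\leq3r$. In the same way $\sum\alpha_i\geq-3r$. Thus the left endpoints of the intervals have a nonpositive sum, and the right endpoints have a nonnegative sum. The claim follows.

The mixed area $m(S,S')=|S+S'|-|S|-|S'|$ is monotone, translation invariant, and homogeneous in each argument \cite[Section 5.1]{Schneider}. Therefore $m(S,S')\leq r\,m(K,S')=r\,w(S')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gluing}]
Let $V$ be the space of $\widetilde M$, and let $V_i$ be the span of $M_i$. The rank condition implies that $V_1\cap V_2$ is the span $L$ of $T$. Hence $V/L=V_1/L\oplus V_2/L$, and the same holds for the lattices. Since $Q_{\widetilde M}=\conv(Q_{M_1}\cup Q_{M_2})$, the three norms are related by
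$$\|\eta\|=\min\{\|\eta_1\|_1+\|\eta_2\|_2\mid\eta=\eta_1+\eta_2,\ \eta_i\in V_i\}.$$
If $T$ is empty, then integrating $e^{-\|\eta\|}$ gives (i). Otherwise, for $\xi=\xi_1+\xi_2$ with $\xi_i\in V_i/L$, we obtain
$$c(\xi)=c_1(\xi_1)+c_2(\xi_2),\qquad S(\xi)=S_1(\xi_1)+S_2(\xi_2),\qquad\mu=\mu_1\times\mu_2,$$
where the index $i$ refers to $M_i$.

For (ii), integrate the inequality $|S_1|+|S_2|+2\leq\frac12(|S_1|+2)(|S_2|+2)$ and use \eqref{eq:element}.

For (iii), note that $\mu_i$ has total mass $n_i$. By \eqref{eq:widths} and \eqref{eq:triangle},
$$\int w(S_i)\,d\mu_i=W_i\qquad\text{and}\qquad\int\big(|S_i|+w(S_i)\big)\,d\mu_i=N_i-6n_i.$$
In particular $0\leq W_i\leq N_i-6n_i$. The function $w$ is additive under Minkowski sums, so \eqref{eq:triangle} and Lemma \ref{l:mixed} yield
\begin{align*}
N(\widetilde M)&\leq\iint\Big(|S_1|+w(S_1)+|S_2|+w(S_2)+6+\tfrac14w(S_1)w(S_2)\Big)\,d\mu_1\,d\mu_2\\
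&=(N_1-6n_1)n_2+n_1(N_2-6n_2)+6n_1n_2+\tfrac14W_1W_2,
\end{align*}
which is the stated bound.
\end{proof}

\section{The upper bound}
\label{sec:bound}

We now combine the previous two sections. For $d\geq0$, let
$$B_d=\binom{2d}{d},\qquad C_d=\frac49\cdot54^{d/3},\qquad U_d=\max\{B_d,C_d\}.$$

\begin{thm}\label{thm:volume}
Every regular matroid $M$ of rank $d$ satisfies $N(M)\leq U_d$. For $d\geq24$ we have $U_d=\binom{2d}{d}$, and equality holds if and only if the simplification of $M$ is the cycle matroid of $K_{d+1}$.
\end{thm}

\begin{thm}\label{thm:vertices}
A totally unimodular polyhedron in $\R^d$ has fewer than $1.44\binom{2d}{d}$ vertices. If $d\geq 24$, then the maximum number of vertices is exactly $\binom{2d}{d}$.
\end{thm}

The proofs use the following numerical facts.

\begin{lemma}\label{l:numbers}
The sequence $U_d$ has the following properties.
\begin{itemize}
\item[(i)] $U_d<1.44\,B_d$ for all $d$, and $C_d<B_d$ for $d\geq24$.
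\item[(ii)] $3<U_{d+1}/U_d<4$ for $d\geq1$.
\item[(iii)] $U_pU_q<U_{p+q}$ for $p,q\geq1$.
\item[(iv)] $\frac12U_pU_q<U_{p+q-1}$ and $\frac94U_pU_q\leq U_{p+q}$ for $p,q\geq2$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $B_{d+1}/B_d=4-\frac2{d+1}$ and $C_{d+1}/C_d=54^{1/3}=3.7797\ldots$. Hence $C_d/B_d$ increases up to $d=9$ and decreases afterwards. Now (i) follows from $C_9/B_9=69984/48620<1.44$ and from
$$C_{24}=32\,134\,205\,039\,616<32\,247\,603\,683\,100=B_{24}.$$

Both $B_d$ and $C_d$ are log-convex sequences with consecutive ratios below $4$, so the same is true of their maximum. That is, $U_{d+1}/U_d$ is nondecreasing and smaller than $4$. The first terms are
$$U_0=1,\quad U_1=2,\quad U_2=C_2=6.349\ldots,\quad U_3=C_3=24,\quad U_4=C_4,$$
and (ii) follows. By log-convexity, the quotients $U_{p+q}/(U_pU_q)$ and $U_{p+q-1}/(U_pU_q)$ are nondecreasing in both $p\geq1$ and $q\geq 1$. So it is enough to check (iii) and (iv) for the smallest allowed values. There we have $U_1^2<U_2$, $\frac12U_2^2<U_3$, and $\frac94U_2^2=U_4$.
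\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
We use induction on $d$, and we may assume that $M$ is simple. If $M$ is graphic, which includes the case $d\leq1$, then $N(M)\leq B_d$ by Proposition \ref{prop:graphic}. If $M$ is cographic and $d\geq2$, then $N(M)\leq C_d$ by Theorem \ref{thm:cographic}. We show that $N(M)<U_d$ in every other case. In view of Proposition \ref{prop:graphic} and Lemma \ref{l:numbers}(i), this will also prove the statement about equality.

Suppose first that $M=R_{10}$. In the binary representation each vector has an odd number of nonzero entries, so each circuit has even size. A vertex $x$ of $P_M$ takes the values $\pm1$ on a basis, and any other vector of the system is a signed sum of an odd number of vectors of this basis. Hence $x(a_e)=\pm1$ for every $e$. By Lemma \ref{l:cauchy}, we get $N(M)=2N(M/e)\leq2U_4<U_5$.

Otherwise Theorem \ref{thm:seymour} applies, and $N(M)\leq N(\widetilde M)$. The ranks $d_i=r(M_i)$ satisfy $r(T)<d_i<d$. Thus the induction hypothesis holds for $M_1$, $M_2$, and their contractions. We use the notation of Theorem \ref{thm:gluing}.

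\textbf{Case 1:} $T$ is empty. Then $N(M)\leq U_{d_1}U_{d_2}<U_d$ by Lemma \ref{l:numbers}(iii).

\textbf{Case 2:} $T$ is a single element. Then $d_1,d_2\geq2$, and $N(M)\leq\frac12U_{d_1}U_{d_2}<U_d$ by Lemma \ref{l:numbers}(iv).

\textbf{Case 3:} $T$ is a triangle. Then $d_1,d_2\geq3$ and $d=(d_1-1)+(d_2-1)$. Put $\nu_i=n_i/U_{d_i-1}$. Since $n_i\leq U_{d_i-2}$, Lemma \ref{l:numbers}(ii) gives $0<\nu_i<\frac13$. We also have
$$N_i\leq U_{d_i}\leq4U_{d_i-1}\qquad\text{and}\qquad0\leq W_i\leq(3-6\nu_i)\,U_{d_i-1}.$$
Hence by Theorem \ref{thm:gluing}(iii),
\begin{align*}
\frac{N(M)}{U_{d_1-1}U_{d_2-1}}&\leq4\nu_1+4\nu_2-6\nu_1\nu_2+\frac{(3-6\nu_1)(3-6\nu_2)}{4}\\
&=\frac94-\frac{\nu_1+\nu_2}{2}+3\nu_1\nu_2<\frac94.
\end{align*}
The last step holds because $3\nu_1\nu_2<\min\{\nu_1,\nu_2\}$. Now Lemma \ref{l:numbers}(iv) gives $N(M)<U_d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vertices}]
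If the polyhedron has a vertex, then the rows of its constraint matrix form a unimodular system of rank $d$. The upper bounds follow from Proposition \ref{prop:vertices_vs_volume}, Theorem \ref{thm:volume}, and Lemma \ref{l:numbers}(i). By Propositions \ref{prop:graphic} and \ref{prop:vertices_vs_volume}, some polytope of the form \eqref{eq:difference} has $\binom{2d}{d}$ vertices.
\end{proof}

\begin{remark}
The same bounds hold for $\{x\in\R^m\mid Ax=b,\ \ell\leq x\leq u\}$, where $A$ is totally unimodular and $d=m-\operatorname{rank}A$. Indeed, the coordinate functionals on the kernel of $A$ form a unimodular system of rank $d$, which represents the dual of the column matroid of $A$.
\end{remark}

\section{Small dimensions}
\label{sec:small}

The restriction $d\geq24$ comes only from the cographic estimate, in the following sense.

\begin{prop}\label{prop:reduction}
Suppose that $N^*(G)\leq\binom{2d}{d}$ whenever $2\leq d\leq D$ and $G$ is a connected bridgeless cubic graph on $2d-2$ vertices. Then $N(M)\leq\binom{2d}{d}$ for every regular matroid $M$ of rank $d\leq D$.
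\end{prop}

\begin{proof}
Repeat the induction in the proof of Theorem \ref{thm:volume} with $B_d$ in place of $U_d$. Cographic matroids are covered by Lemma \ref{l:cubic} and the hypothesis. The sequence $B_d$ is log-convex, and we have $2B_4<B_5$, $B_1^2<B_2$, and $\frac12B_2^2<B_3$. So $R_{10}$ and Cases 1 and 2 are handled as before. The same goes for Case 3 when $d_1,d_2\geq4$, because $B_2/B_3<\frac13$ and $\frac94B_3^2=900<924=B_6$.

It remains to consider Case 3 with, say, $d_1=3$. Then $n_1=2$, $N_1\leq20$, and $W_1\leq3\cdot6-12=6$. Theorem \ref{thm:gluing}(iii) gives
$$N(M)\leq2N_2+8n_2+\tfrac32W_2\leq2N_2+\tfrac32(W_2+6n_2)\leq\tfrac72N_2.$$
As $d_2\geq3$, we have $\frac72B_{d_2}\leq B_{d_2+1}=B_d$.
\end{proof}

\begin{cor}
For $d\leq4$, the maximum number of vertices of a totally unimodular polyhedron in $\R^d$ is $\binom{2d}{d}$.
\end{cor}

\begin{proof}
The cographic matroid of a planar graph is graphic, and the only non-planar cubic graph on at most six vertices is $K_{3,3}$. So it is enough to show that $N^*(K_{3,3})\leq70$.

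Each vertex $x$ of $P_{M^*(K_{3,3})}$ is a unit flow around a cycle of length $4$ or $6$. Let $X_4$ and $X_6$ be the sums of the numbers $N_x$ over the vertices of these two types. There are $18$ oriented cycles of length $4$, and a facet with four vertices has $N_x=1$. Thus $X_4\leq18$. Deleting any edge of $K_{3,3}$ leaves a subdivision of $K_4$, for which $N^*=20$. Summing Lemma \ref{l:cauchy} over the nine edges, we get $\frac12(4X_4+6X_6)=180$. Hence $N^*(K_{3,3})=X_4+X_6=60+\frac13X_4\leq66$.
\end{proof}

We expect that the remaining dimensions are not exceptional.

\begin{conject}
Every regular matroid $M$ of rank $5\leq d\leq23$ satisfies $N(M)\leq\binom{2d}{d}$.
\end{conject}

By Proposition \ref{prop:reduction}, it suffices to verify this for cubic graphs with at most $44$ vertices.

Finally, Heller's theorem and Theorem \ref{thm:volume} can both be read as statements about the $h^*$-vector of $Q_M$. For $K_{d+1}$, its entries are $h^*_k=\binom dk^2$ \cite{ABHPS}. Heller's theorem says that the complete graph maximizes $h^*_1$. We have shown that for $d\geq24$ it also maximizes the sum of the entries.

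\begin{problem}
Does $h^*_k(Q_M)\leq\binom dk^2$ hold for every regular matroid $M$ of rank $d$ and every $k$?
\end{problem}

\end{document}
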